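\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Blow-up with bounded curvature]{Finite-time blow-up with bounded curvature for three-dimensional water waves with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct irrotational solutions of the unforced three-dimensional free-boundary Euler equations with surface tension that start from $H^\infty$ data and blow up in finite time with no degeneration of the geometry. The fluid lies over a flat bottom. Up to the blow-up time its surface is a graph that is arbitrarily small in $C^{5/2-\eps}$, and its velocity is arbitrarily small in $C^{1-\eps}$. Nevertheless the $L^2$ norm of the mean curvature, the $H^{1/2}$ norm of the normal velocity and the Lipschitz norm of the velocity tend to infinity. Thus the loss of boundary regularity allowed by the known blow-up criteria occurs without self-intersection and without vorticity, and the H\"older threshold in the criterion of de Poyferr\'e and Nguyen is optimal. The singularity is a cascade of three-wave resonances that reaches infinite frequency, and spatial infinity, in finite time.
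\end{abstract}
\keywords{Free boundary problem, water waves, surface tension, finite-time blow-up, three-wave resonance}
\subjclass[2020]{35Q35, 35R35, 35B44, 76B15, 76B45}
\maketitle
\tableofcontents

\section{Introduction}

Let an ideal fluid occupy the layer $\Omega_t=\{(x,z)\in\R^2\times\R:-1<z<\eta(t,x)\}$. With gravity $g>0$ and unit surface tension, its velocity and pressure satisfy
\begin{equation}\label{euler}
\begin{cases}
\p_tv+v\cdot\nabla v+\nabla p=-ge_3,\quad \dv v=0,&\text{in }\Omega_t,\\
p=H,\quad \p_t\eta=\sqrt{1+|\nabla\eta|^2}\,v_n,&\text{on }z=\eta,\\
v_3=0,&\text{on }z=-1.
\end{cases}
\end{equation}
Here $H=-\dv(\nabla\eta/\sqrt{1+|\nabla\eta|^2})$ is the mean curvature and $v_n$ is the normal velocity. We consider potential flows. If $\psi$ is the trace of the potential and $G(\eta)$ the Dirichlet--Neumann operator, then \eqref{euler} becomes \cite{CrS}
\begin{equation}\label{ww}
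\p_t\eta=G(\eta)\psi,\qquad
\p_t\psi=-g\eta-H-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}.
\end{equation}
We abbreviate this as $\p_tU=\cN(U)$, with $U=(\eta,\psi)$, and use the Sobolev and H\"older spaces
\[
\cH^s=H^{s+1/2}(\R^2)\times H^s(\R^2),\qquad \cC^\sigma=C^{\sigma+1/2}(\R^2)\times C^\sigma(\R^2).
\]

The problem with surface tension is locally well posed \cite{CS1,SZ,ABZ}, and in several settings small localized data give global solutions \cite{GMS,DIPP,W}. The established singularities of smooth irrotational flows are geometric. The surface may touch itself \cite{CCFGG,CS2}, or a cavity may collapse \cite{LY}. Self-similar corners have recently been constructed in two dimensions \cite{CCGGP}. Those solutions are locally smooth, and formal asymptotics attribute the corner to the focusing of high frequencies already present in the data.

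The blow-up criteria leave room for more. For closed surfaces, Hao, Luo and Yang \cite{HLY} prove that breakdown involves one of the following:
\begin{enumerate}
\item[(i)] self-intersection;
\item[(ii)] loss of Sobolev regularity of the surface or of its mean curvature;
\item[(iii)] loss of Sobolev regularity of the normal velocity;
\item[(iv)] divergence of $\int\|\nabla v\|_{L^\infty}dt$, where the vorticity may replace $\nabla v$ in simply connected domains.
\end{enumerate}
See \cite{LZ} for periodic graphs. For \eqref{ww}, de Poyferr\'e and Nguyen \cite{PN} show that a solution continues while the depth stays bounded below and the $\cC^\sigma$ norm stays bounded for some $\sigma>2$. Their work responds to two questions of Craig and Wayne \cite[Problem 3]{CW}: which H\"older bounds keep smooth solutions smooth, and can breakdown be attributed to a geometric event such as divergence of the curvature?

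This paper shows that a nearly flat surface can lose regularity by itself.

\subsection{Main results}

\begin{theorem}\label{main}
For every $\eps\in(0,1/2)$ there are $T\in(0,\eps)$ and a solution $U\in C([0,T);\cH^\infty)$ of \eqref{ww} with the following properties.
\begin{enumerate}
\item[(1)] Regular geometry: $U$ is bounded in $\cC^\sigma$ for every $\sigma<2$, and
\[
\sup_{0\le t<T}\big(\|U(t)\|_{\cC^{2-\eps}}+\|U(t)\|_{\cH^{3/2-\eps}}\big)\le\eps .
\]
\item[(2)] Blow-up: as $t\nearrow T$,
\[
\|\eta(t)\|_{H^2}\to\infty,\qquad \|\p_t\eta(t)\|_{H^{1/2}}\to\infty,\qquad \|\nabla v(t)\|_{L^\infty(\Omega_t)}\to\infty .
\]
\end{enumerate}
\end{theorem}

As in \cite{PN}, we read ``smooth'' in the questions of Craig and Wayne as $H^\infty$.

\begin{theorem}\label{sharp}
Let $\sigma>0$, $\sigma\ne2$. The following assertion holds if and only if $\sigma>2$: every solution of \eqref{ww} in $C([0,T);\cH^\infty)$, $T<\infty$, that is bounded in $\cC^\sigma$ and has depth bounded below extends beyond $T$. Moreover, $\|H\|_{L^2}$ and $\|v_n\|_{H^{1/2}}$ can tend to infinity in finite time while the height, slope, curvature and velocity stay uniformly small.
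\end{theorem}

\begin{remark}
In the layer, therefore, alternatives (ii) and (iii) occur with no self-intersection and with zero vorticity. They occur already at the scale-invariant level of regularity.
\end{remark}

\begin{remark}
The waves that carry the singularity leave every bounded set as $t\nearrow T$. The proof uses both the unbounded horizontal extent and the finite depth. It does not treat closed drops or periodic waves, and it gives no stability of the blow-up.
\end{remark}

\subsection{The mechanism and comparison with other constructions}

Short capillary waves have frequency $|k|^{3/2}$ and interact through resonant triads \cite{ZF}. We arrange infinitely many cycles of collisions between wave packets. A cycle starts with one strong packet, the \emph{pump}, of wavenumber about $\kappa$. It ends with a new pump of wavenumber about $\theta\kappa$, where $1\ll\theta\ll\kappa$.
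\begin{enumerate}
\item[(a)] The pump amplifies extremely small waves, the \emph{seeds}, that are present in the initial data. This is the decay instability of \cite{Ha}. The amplified waves amplify further seeds. The outcome is one \emph{signal} and about $\theta^{3/2}$ \emph{helpers}, all of prescribed shape.
\item[(b)] The signal crosses the helpers one at a time. Each crossing converts it almost completely to the sum frequency.
\item[(c)] A last collision reshapes the signal into the new pump.
\end{enumerate}
A cycle loses energy but gains in the critical norm $H^2$, and the durations of the cycles are summable. The construction is very unstable. We therefore solve the equations up to exponentially small errors, and remove these errors backward in time.

Several ingredients have precedents. Cascades along designed resonances appear in \cite{CKSTT}, and blow-up by a self-replicating machine in \cite{T}. Successive amplification of small high-frequency layers drives the vorticity blow-up in \cite{CM,ABC}. For the three-wave approximation of water waves see \cite{SW}, and for its characteristic form see \cite{K}. Iteration to exponential accuracy follows \cite{N}, and the backward construction follows \cite{Me}.

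\subsection{Paper structure}
Section \ref{s2} collects facts on \eqref{ww} and on triads. Section \ref{s3} analyzes the three kinds of collision, and Section \ref{s4} assembles them. Section \ref{s5} builds approximate solutions of \eqref{ww}. The theorems are proved in Sections \ref{s6} and \ref{s7}.

\section{Auxiliary results}\label{s2}

All cutoff functions are of Gevrey class $3/2$. We fix $0\le\chi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

\subsection{The water wave operator}
Let $X=C^{2,1/4}\times C^{1,1/4}$ and $G_0=|D_x|\tanh|D_x|$.

\begin{lemma}\label{analytic}
There are $\eps_0,c_0>0$ such that the following holds on the ball of radius $\eps_0$ in $X$.
\begin{enumerate}
\item[(i)] $\cN=\sum_{m\ge1}\cN_m$, where $\cN_m:X^m\to C^{1/4}$ is multilinear, translation invariant and of norm at most $C(2\eps_0)^{-m}$.
\item[(ii)] $|\cN(U)-\cN(U')|(x)\le C\sup_{x'}e^{-c_0|x-x'|}\|U-U'\|_{X(B(x',1))}$.
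\item[(iii)] Each $\cN_m$ is a finite sum of compositions of products, $\nabla$ and $G_0$. A term of the first component has one factor $\psi$ and total order $m$. Apart from $-g\eta$, a term of the second has two factors $\psi$ and order $m$, or no factor $\psi$ and order $m+1$. In particular
\begin{equation}\label{N2}
\cN_2(U,U)=\big(-\dv(\eta\nabla\psi)-G_0(\eta G_0\psi),\ \tfrac12(G_0\psi)^2-\tfrac12|\nabla\psi|^2\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The map $z\mapsto z+(1+z)\eta$ turns the equation for the potential into $\dv(\mathsf A\nabla\phi)=0$ in the flat strip. The matrix $\mathsf A$ is analytic in $(\eta,\nabla\eta)$ and is the identity at $\eta=0$. The flat problem, with a Dirichlet condition on top and a Neumann condition at the bottom, is invertible in $C^{1,1/4}$. A Neumann series gives (i). Conjugation by $e^{c_0\langle x-x_0\rangle}$ is a further small perturbation, which gives (ii). Part (iii) is the expansion of \cite{CrS}.
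\end{proof}

We use the local theory of \cite{ABZ} in $\cH^s$, $s>3$. We also use the following estimate from \cite[Theorem 1.2 and item 2 of the remark after it]{PN}:
\begin{equation}\label{PN}
\|U(t)\|_{\cH^s}\le C\|U(t_1)\|_{\cH^s}\exp\Big(C\Big|\int_{t_1}^t\big(\|\eta\|_{C^{5/2+\eps}}+\|\nabla\psi\|_{B^1_{\infty,1}}\big)dt'\Big|\Big),\qquad |t-t_1|\le1 .
\end{equation}
The constant depends only on $s$, $\eps$, a lower bound for the depth, and upper bounds for the energy, $\|\eta\|_{C^{2+\eps}}$ and $\|\nabla\psi\|_{B^0_{\infty,1}}$. By reversibility it applies in both time directions.

\begin{lemma}\label{stab}
Let $\eps_0$ be small, $0<\eps<1/4$ and $K\ge1$. Let $U_1\in\cH^\infty$ and $Y\in C^1([t_0,t_1];\cH^\infty)$, with $t_1-t_0\le1$, satisfy
\begin{gather*}
\|Y\|_X+\|Y\|_{\cH^{1/2}}\le\eps_0/2,\qquad \int\|Y\|_{\cC^{2+\eps}}dt\le K,\qquad \|Y\|_{\cH^{20}}+\|U_1\|_{\cH^{20}}\le e^K,\\
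\|\p_tY-\cN(Y)\|_{\cH^4}+\|U_1-Y(t_1)\|_{\cH^{1/2}}\le\beta\le e^{-C_\eps K}.
\end{gather*}
Then the solution with $U(t_1)=U_1$ exists on $[t_0,t_1]$, and
\[
\|U-Y\|_{\cH^5}\le\beta^{1/2},\qquad \|U\|_{\cH^s}\le e^{C_{s,\eps}K}\|U_1\|_{\cH^s}\quad(s>3).
\]
\end{lemma}

\begin{proof}
Let $E$ be the Hamiltonian. Its kinetic part is the minimum of $\frac12\int\mathsf A\nabla\phi\cdot\nabla\phi$ over extensions $\phi$ of $\psi$. The second variation of this part in the direction $w=(\dot\eta,\dot\psi)$ is
\[
\min_{\varphi|_{z=0}=\dot\psi}\int\mathsf A\nabla\varphi\cdot\nabla\varphi+2\mathsf A'[\dot\eta]\nabla\phi\cdot\nabla\varphi+\tfrac12\mathsf A''[\dot\eta,\dot\eta]\nabla\phi\cdot\nabla\phi .
\]
At $Y$, both $\|\eta\|_{W^{1,\infty}}$ and $\|\nabla\phi\|_{L^\infty}$ are small. Hence $\mathcal E(w)=E''(Y)(w,w)+C\|w\|_{H^{-1}}^2$ is equivalent to $\|w\|_{\cH^{1/2}}^2$, and $\|\cN'(Y)w\|_{H^{-1}}\le C\|w\|_{\cH^{1/2}}$.

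Along the linearized flow, $E''(Y)(w,w)$ changes only through the time dependence of $Y$. Differentiating the coefficients above and those of the area term gives
\[
|\tfrac d{dt}\mathcal E|\le C\big(1+\|\p_t\eta\|_{W^{1,\infty}}+\|\nabla\p_t\phi\|_{L^2_zL^\infty_x}\big)\mathcal E .
\]
The function $\p_t\phi$ has trace $\p_t\psi$ and solves $\dv(\mathsf A\nabla\p_t\phi)=-\dv(\p_t\mathsf A\nabla\phi)$. Schauder and interior gradient estimates give
\[
|\nabla\p_t\phi|\le C_\eps\big(\|\p_t\eta\|_{C^{1+\eps}}+|z|^{\eps-1/2}\|\p_t\psi\|_{C^{1/2+\eps}}\big).
\]
By the equation, the growth rate of $\mathcal E$ is thus at most $C_\eps(1+\|Y\|_{\cC^{2+\eps}})$.

Now let $w=U-Y$. While $\|w\|_{\cH^5}\le\beta^{1/2}$, estimate \eqref{PN} gives the stated $\cH^s$ bounds. By elliptic regularity in the strip and interpolation with $\cH^{20}$,
\[
\|\cN(Y+w)-\cN(Y)-\cN'(Y)w\|_{\cH^{1/2}}\le(2+\|Y\|_{\cH^5})^C\|w\|_{\cH^5}^2,\qquad
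\|w\|_{\cH^5}\le e^{CK}\|w\|_{\cH^{1/2}}^{3/4}.
\]
Gr\"onwall's inequality gives $\|w\|_{\cH^{1/2}}\le e^{CK}\beta$, which closes the bootstrap.
\end{proof}

\subsection{Resonant triads}
Put $\omega(k)=|k|^{3/2}$ and $c(k)=\nabla\omega(k)$. A packet with wavevector $k$ and amplitude $A(t,x)$ is
\begin{equation}\label{packet}
(\eta,\psi)=\operatorname{Re}\big[(i|k|^{-1/4},|k|^{1/4})Ae^{i(k\cdot x-\omega(k)t)}\big].
\end{equation}
A triad satisfies $k_3=k_1+k_2$ and $\omega_3=\omega_1+\omega_2$. The cubic Hamiltonian $\frac12\int\eta(|\nabla\psi|^2-(|D_x|\psi)^2)$ gives the three-wave system
\begin{equation}\label{twi}
(\p_t+c_1\cdot\nabla)A_1=-V\bar A_2A_3,\quad(\p_t+c_2\cdot\nabla)A_2=-V\bar A_1A_3,\quad(\p_t+c_3\cdot\nabla)A_3=VA_1A_2 .
\end{equation}
With $h_j=|k_1|+|k_2|+|k_3|-2|k_j|$, the coefficient is, up to a numerical factor,
\[
V=(|k_1||k_2||k_3|)^{1/4}\Big(\frac{h_1h_2}{|k_3|^{1/2}}-\frac{h_1h_3}{|k_2|^{1/2}}-\frac{h_2h_3}{|k_1|^{1/2}}\Big).
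\]
If $|k_1|=|k_2|=1$, the bracket is $2(2^{2/3}-1)^2$. If $|k_2|=1$ and $|k_1|\to\infty$, it tends to $5/3$, so that $V\sim|k_1|^{1/2}|k_2|^{7/4}$. We use only triads close to one of these two regimes.

For a triad written $k_P=k_S+k_I$, call $\varsigma=\omega_I/\omega_P$ its \emph{shape}. If $k_P=e_1$, then $|k_I|=\varsigma^{2/3}$ and $2k_I\cdot e_1=1+\varsigma^{4/3}-(1-\varsigma)^{4/3}$. At $\varsigma=1/2$, the vector $k_I$ is turned from $k_P$ by $\pm\arccos2^{-1/3}\approx\pm37.5^\circ$, and
\begin{equation}\label{sym}
c_P-c_I\perp k_I,\qquad c_S-c_I\perp k_P .
\end{equation}
For a positive turn, direct differentiation gives, to two decimals,
\begin{equation}\label{der}
\tfrac d{d\varsigma}\big|_{1/2}\big(\arg k_I,\ \arg(c_I-c_P),\ \arg(c_I-c_S)\big)=(-1.02,\,-0.87,\,-1.89).
\end{equation}
We need only that these three numbers are nonzero and distinct.

\begin{lemma}\label{nonres}
Suppose that $\theta^{-2}\le|k_j|\le\theta^2$ in a triad, with $\theta\ge2$. If $(m_1,m_2)\in\mathbb Z^2\setminus\{0,1\}^2$, then
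\[
f(m_1,m_2):=\omega(m_1k_1+m_2k_2)-m_1\omega_1-m_2\omega_2\ge\theta^{-C}.
\]
\end{lemma}

\begin{proof}
The function $f$ is convex and vanishes at the corners of the unit square. Its second derivative along each side is at least $\theta^{-C}$. So at each corner both outward partial derivatives are at least $\theta^{-C}/2$. Every other lattice point lies in the outward quadrant of some corner, and $f$ lies above its tangent plane at that corner.
\end{proof}

A collision of three resonant packets will be called a \emph{gate}. Name its waves $S,I,P$. Introduce coordinates centered at the gate, and rescale the amplitudes, by
\begin{gather*}
(t,x)=a_1y_1(1,c_S)+a_2y_2(1,c_I)+a_3y_3(1,c_P),\qquad a_1,a_3>0,\\
S=V|a_2a_3|^{1/2}A_S,\qquad I=V|a_1a_3|^{1/2}A_I,\qquad P=V|a_1a_2|^{1/2}A_P .
\end{gather*}
In a \emph{merging gate}, $k_S=k_I+k_P$ and $a_2>0$. In an \emph{amplifier}, $k_P=k_S+k_I$ and $a_2<0$, and we replace $A_I$ by $-\bar A_I$. In both cases \eqref{twi} becomes
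\begin{equation}\label{gate}
\p_1S=PI,\qquad\p_2I=-\bar PS,\qquad\p_3P=-\bar IS .
\end{equation}
We prescribe $S=0$, $I$ and $P$ for very negative $y_1$, $y_2$ and $y_3$ respectively. In an amplifier this prescribes the wave $I$ \emph{after} the collision. Its value before the collision is the seed.

Let $\nu$ be the sum of the operator norms on $L^2(\R)$ of the kernels $\sup_{y_2}|I|$ and $\sup_{y_1}|S|$.

\begin{lemma}\label{goursat}
Let $(S,I,P)$ be bounded in a coordinate box, and let $\nu$ be smaller than an absolute constant. Then the linearization of \eqref{gate}, with sources $f$ and data on the three lower faces, has a unique solution. It satisfies
\[
\|\dot S\|_{L^2_3L^\infty_1L^2_2}+\|\dot I\|_{L^2_3L^\infty_2L^2_1}+\|\dot P\|_{L^2_{1,2}L^\infty_3}\le C\|\mathrm{data}\|_{L^2}+C(\mathrm{diam})^{1/2}\|f\|_{L^2},
\]
where $C$ does not depend on the size of $P$.
\end{lemma}

\begin{proof}
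For fixed $y_3$, the terms $P\dot I$ and $-\bar P\dot S$ cancel in $\p_1|\dot S|^2+\p_2|\dot I|^2$. Integration over subrectangles bounds the first two norms by the data, the sources and
\[
\|I\dot P\|_{L^2_3L^1_1L^2_2}+\|S\dot P\|_{L^2_3L^1_2L^2_1}\le\nu\|\dot P\|.
\]
Integration of the third equation bounds $\|\dot P\|$ by its data, its source and $\nu(\|\dot S\|+\|\dot I\|)$. Absorb the terms containing $\nu$. Existence follows by successive approximation.
\end{proof}

\section{Three kinds of collision}\label{s3}

\subsection{Parameters}
Let $M=M(\kappa)$ increase to infinity, and set
\begin{equation}\label{param}
\theta=\kappa^{M^{-10}},\quad\tau=\kappa^{-M^{-5}},\quad\ell=\tau\kappa^{1/2},\quad\Lambda=\theta^\delta,\quad R=\theta^{0.6},\quad J=M^{20}.
\end{equation}
The small constant $\delta$ is fixed in Section \ref{s4}. Numbers of steps are rounded to integers.

Exponents $C$ never depend on $M$, and \emph{polynomial} means bounded by $\theta^C$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $M$, and these estimates concern derivatives of order at most $M^{100}$. We let $M$ grow so slowly that $M(\kappa^2)-M(\kappa)\le M^{-20}$ and that every constant below that depends only on $M$ is at most $\log\theta$. On a first reading $M$ may be taken constant. Its growth serves to reach $H^\infty$ and all $\sigma<2$.

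Cycle $n\ge0$ has wavenumber $\kappa_n$, where $\kappa_0$ is large and $\kappa_{n+1}\sim\theta_n\kappa_n$. Hence $\theta_{n+1}=\theta_n^{1+O(M^{-10})}$ and $\tau_{n+1}/\tau_n=\theta_n^{-(1+o(1))M^{-5}}$. Within a cycle we measure wavevectors, times, lengths and amplitudes in the units
\[
\kappa,\qquad\tau,\qquad\ell,\qquad\kappa^{-9/4}\tau^{-1}.
\]
This leaves \eqref{twi} unchanged. For $|k|\sim1$, the \emph{action} $\int|A|^2dx$ in these units is comparable to $\|\eta\|_{H^2}^2$.

Let $\theta^C\le\fr\le\theta^{CM}$, and let $Z$ be a constant vector field. We call $f$ \emph{slow along $Z$}, and write $f=O_Z(\beta)$, if $|Z^m\p^\alpha f|\lesssim\beta\fr^{|\alpha|}$. An error $O(\kappa^{-10M})$ is \emph{negligible}.

Each lemma below gives a solution of \eqref{twi} up to a negligible error and describes its support. A source or an incoming perturbation is \emph{admissible} if its support obeys the same description, possibly with larger implicit constants. We also prove:
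\begin{enumerate}
\item[(L)] For admissible sources and incoming perturbations that are $O_Z(\beta)$, on a time interval of polynomial length, the linearized system has an admissible solution $O_Z(\fr^C\beta)$, up to $\beta$ times a negligible error.
\end{enumerate}
Property (L) will be used $O(M)$ times in each cycle.

\subsection{The amplifier}
Put $\xi=y_2-y_1$ and $Z=\Lambda(\p_1+\p_2)$, and let $L\ge\Lambda^2$. A packet is an \emph{$(a,L)$-target} if, for $a_1=a$, some $a_3$ and one sign, it is a real function
\[
I_0(y_1,y_3)=O_Z(\Lambda^{-2})\quad\text{supported in }|y_1|\le L,\ |y_1\pm y_3|\lesssim\Lambda .
\]
A real function $P_0(y_1,y_2)$ is an \emph{$L$-mirror} if, on the set $\min(|y_1|,|y_2|)\le2L$, it is supported in $|\xi|\lesssim1$ and
\[
-1\le P_0\lesssim\Lambda,\qquad P_0\ge\Lambda\ \text{ for }|\xi|\le1,\qquad ZP_0=O_Z(1).
\]

\begin{lemma}\label{amp}
For such data, \eqref{gate} has a real solution, up to a negligible error, with $S=I=0$ for $\xi\ge1$. Both $I$ and $S$ are $O_Z(\Lambda^{-2})$. They are supported in $|y_j|\le L+O(\Lambda)$, $|y_j\pm y_3|\lesssim\Lambda$, with $j=1$ for $I$ and $j=2$ for $S$. The difference $P-P_0$ is slow and is supported in $|y_1|,|y_2|\le2L$, $|\xi|\lesssim\Lambda$. Moreover $\nu\lesssim\Lambda^{-1}$, and \textup{(L)} holds.
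\end{lemma}

Thus a negligible seed suffices to produce the target.

\begin{proof}
Write $\p_\parallel=\p_1+\p_2$. Let $\varrho(\xi)$ vanish on the slab that contains the mirror and to its right, and equal $1$ from one unit to its left. Consider the model problem
\[
(-\p_\xi+\tfrac12\varrho\p_\parallel)S=P_0I+f_1,\qquad(\p_\xi+\tfrac12\varrho\p_\parallel)I=-P_0S+f_2,
\]
with sources that vanish for $\xi\ge\xi_*$, where $0\le\xi_*<1$. In the slab it reads
\[
\p_\xi(S\pm I)=\mp P_0(S\pm I)-f_1\pm f_2 .
\]
Transport $I$ up to the slab. Solve for $S-I$ from the right with zero data, and then for $S+I$ from the left. Finally transport $S$ to the left. Since $P_0\ge-1$, the solution is $O_Z(\beta)$ whenever the data and the $L^1_\xi L^\infty$ norms of the sources are.

For $\xi>\xi_*$ we have $S=I$, and both decay at the rate $P_0\ge\Lambda$. Cutting them off before $\xi_*+J^{-2}$ produces a negligible error. We begin with $\xi_*=0$ and increase it by $J^{-2}$ at each use, so that it stays below $1$. Admissibility includes vanishing beyond the current $\xi_*$.

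Iterate this construction. At each step compute $P-P_0=-\int^{y_3}\bar IS$, and put the omitted terms into the sources. The term $(1-\varrho)\p_\parallel$ is supported in $|\xi|\lesssim1$ and gains $\Lambda^{-1}$. The function $P-P_0$ is $O_Z(\Lambda^{-3})$ and is supported in $|\xi|\lesssim\Lambda$, so the terms containing it gain $\Lambda^{-2}$. Successive differences therefore shrink by $O(\Lambda^{-1})$, and each step preserves the form of the supports. After $J$ steps the error is negligible.

Schur's test gives the bound on $\nu$. For (L), use the same iteration. The terms $(P-P_0)\dot I$, $(P-P_0)\dot S$ and those containing $\int^{y_3}(\bar I\dot S+S\overline{\dot I})$ again gain $\Lambda^{-2}$.
\end{proof}

\subsection{The ladder}
Fix a large constant $p_0$. Define the signal and helper wavevectors
\[
k_j=(p_j,(-1)^j/2),\qquad q_j=k_{j+1}-k_j,
\]
by the resonance condition $\omega(k_{j+1})=\omega(k_j)+\omega(q_j)$. It gives $p_{j+1}-p_j=\frac23p_j^{-1/2}+O(p_j^{-3/2})$. Let $N\sim\theta^{3/2}$ be the first index with $p_N\ge\theta$. Write $c_j=c(k_j)$, $u_j=c(q_j)$ and $\pm=(-1)^{j+1}$. To leading order in each component,
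\begin{equation}\label{vel}
c_{j+1}-c_j\simeq\tfrac32p_j^{-1/2}(\tfrac13p_j^{-1/2},\pm1),\qquad c_j-u_j\simeq\tfrac32p_j^{1/2}(1,\mp p_j^{-1/2}).
\end{equation}
Also $u_{j+1,1}-u_{j,1}=O(p_j^{-3/2})$.

For $j<N$, \emph{rung} $j$ is the merging gate with $(k_S,k_I,k_P)=(k_{j+1},k_j,q_j)$. The rungs are far apart along the path of the signal. Near rung $j$ use the coordinates $\xi=x_1-u_{j,1}t$ and $\zeta=(t,x_2)/R$. With $m_l=c_{l,1}-u_{j,1}\sim p_j^{1/2}$, normalize
\[
I=\theta^{1.15}m_j^{1/2}A_I,\qquad S=\theta^{1.15}m_{j+1}^{1/2}A_S,\qquad P=V(m_jm_{j+1})^{-1/2}A_P .
\]
In the frame that follows $I$, the system is
\begin{equation}\label{rung}
\p_\xi I=-\bar PS,\qquad(\p_\xi+b_j\cdot\nabla_\zeta)S=PI,\qquad(1,u_{j,2})\cdot\nabla_\zeta P=-\lambda_j\bar IS .
\end{equation}
Here $|b_j|\sim(Rp_j)^{-1}$ and $\lambda_j\sim\theta^{-1.7}$, so that
\begin{equation}\label{sums}
\sum_{j<N}|b_j|\lesssim\theta^{-0.1},\qquad\sum_{j<N}\lambda_j\lesssim\theta^{-0.2},\qquad\lambda_j\lesssim\theta^{-0.1}|b_j| .
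\end{equation}
The incoming helper is $P_0(\xi)\chi((x_2-u_{j,2}t)/\Lambda R)$, where $P_0\ge0$ is a fixed bump on $[0,1]$ with integral $\pi/2$. The first signal is $I=\chi(\zeta)$. Its action is comparable to $\theta^{-1.1}$.

\begin{lemma}\label{ladder}
The ladder has a real solution, up to a negligible error, with the following properties.
\begin{enumerate}
\item[(i)] Each signal is supported in $|\zeta|\lesssim1$ in its own frame, and $S=0$ for $\xi\le0$. The helper changes only on those of its characteristics that meet both signals.
\item[(ii)] The last signal is a positive bounded multiple of $\chi(\mathsf M\zeta)$, plus $O(\theta^{-0.1})$ with all $\zeta$-derivatives. The multiple is bounded below, and $\mathsf M^{\pm1}$ are bounded.
\item[(iii)] Property \textup{(L)} holds with $Z=0$, and $\nu\lesssim\theta^{-0.05}$ at each rung.
\item[(iv)] The exact linearized map from the incoming to the outgoing signal at rung $j$ has norm at most $1+O(|b_j|)$ in $L^2(dx)$.
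\end{enumerate}
\end{lemma}

\begin{proof}
First freeze $P=P_0(\xi)$. The first two equations of \eqref{rung} are then unitary on every $H^m_\zeta$, and they spread supports by $O(|b_j|)$. If $b_j=0$, they rotate $(I,0)$ into $(0,I)$. In general they do so with an error $O(|b_j|\|I\|_{H^{m+1}})$. Passing to the coordinates of the next rung is a linear change of variables. It is unitary in $L^2$, and its matrix is $\mathrm{Id}+O(p_j^{-2})$, where $\sum p_j^{-2}<\infty$. Thus the frozen ladder is bounded on $H^m$ uniformly in $N$, and it preserves bounded supports. The cutoff in the helper equals $1$ on these supports.

We add $P-P_0$ by iteration, simultaneously at all rungs. Say that a family has size $\beta$ if $I$ and $S$ are $O(\beta)$, and $I=O(\beta|b_j|)$ for $\xi\ge1$, with all $\zeta$-derivatives. The frozen solution has size $1$. The two signals overlap only for $\xi\lesssim|b_j|^{-1}$. For $\xi\ge1$, every cubic term contains a factor $I$. Hence a change of size $\beta$ changes the sources at rung $j$ by $O(\beta\lambda_j)$ in $L^1_\xi H^m$. By \eqref{sums}, the next change has size $O(\beta\theta^{-0.1})$. After $J$ steps we obtain (i) and (ii).

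For (L), use the same iteration in Sobolev norms weighted by $\fr$, with no smallness required of $\dot I$. For $\xi\ge1$, each term in the source of $\dot S$ contains the background $I$ or $P$. That source is therefore still $O(\beta\lambda_j)$. The source of $\dot I$ in this region is $O(\beta\lambda_j/|b_j|)$, and it is not passed to the next rung. So the gain is again $\theta^{-0.1}$.

In the form \eqref{gate}, with $a_1=a_2=Rp_j^{1/2}$ and $a_3=R$, the signals have bounded cross-sections and are $O(\theta^{-0.05})$. This bounds $\nu$.

For (iv), eliminate $\dot P$ in $0\le\xi\le1$. Gr\"onwall's inequality shows that the norm of $(\dot I,\dot S)$ grows there by at most a factor $1+O(\lambda_j)$. For $\xi\ge1$, in the form \eqref{gate}, the background $I$ and $P$ are $O(|b_j|)$ and have bounded cross-sections. By Lemma \ref{goursat}, the source $P\dot I+I\dot P$ adds to $\dot S$ at most $O(|b_j|)$ times the incoming norm.
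\end{proof}

\subsection{The expander}
The \emph{expander} is the merging gate $(k_{N+1},k_N,q_N)$, with
\[
a_1=R\theta^{1/2},\qquad a_2=R\theta^{3.2},\qquad a_3=R,\qquad Z=\p_2 .
\]
Its helper is $P=\mu\chi(y_1)\chi(y_2)$, where $\mu$ is a large constant times $\Lambda\theta^{-0.1}$. In space this helper has width $\sim R$ and length $\sim R\theta^{3.7}$ along $c_N-u_N$. Its action is $\sim\mu^2/\theta$.

The outgoing wave $k_{N+1}$ is the pump of the next cycle. We define $\kappa_{n+1}$ by requiring that its physical wavenumber be $K_0\kappa_{n+1}$, where $K_0$ is a constant fixed in Section \ref{s4}.

\begin{lemma}\label{expander}
The expander has a real solution with bounded cross-sections in the variables $y$. It satisfies \textup{(L)} and $\nu\lesssim\theta^{-0.05}$. In an amplifier of shape close to $1/2$, with suitable $a_1\sim-a_2\sim R$, the new pump is a $c\theta^{2.2}$-mirror.
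\end{lemma}

\begin{proof}
By Lemma \ref{ladder}, the incoming signal is $\theta^{-0.05}(f(y_1,y_3)+O(\theta^{-0.1}))$, where $f\ge0$ is a bump of unit size. All data are small in a bounded box. Successive approximation solves both the nonlinear and the linearized problem, and differentiation in $y_2$ gives (L). The outgoing wave is
\[
S=\mu\theta^{-0.05}\big(\chi(y_2)h(y_3)+O(\theta^{-0.1}+\mu^2)\big),\qquad h=\int\chi(y_1)f\,dy_1\ge0,
\]
with $h\ge c$ near $0$.

In space this packet has thickness $\sim R\theta^{1/2}$. It is $\theta^{2.2}$ times longer along $c_N-c_{N+1}$, which is nearly perpendicular to $k_{N+1}$. By \eqref{sym}, suitable $a_1\sim-a_2\sim R$ in the new amplifier make this axis the diagonal $\xi=0$. There $V\sim\theta^{9/4}$. So $P_0$ is the bracket above times a factor comparable to
\[
\theta^{9/4}R\cdot\frac{\mu\theta^{-0.05}}{\theta^{1/2}R\,\theta^{1.6}}=\mu\theta^{0.1}\sim\Lambda .
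\]
Since $\Lambda(\theta^{-0.1}+\mu^2)\ll1$ for small $\delta$, the mirror conditions follow.
\end{proof}

In the units of the next cycle, this value of $a_1$ is a number $a_*=R\,\theta^{o(1)}$.

\section{The network of packets}\label{s4}

\subsection{Chains of amplifiers}
A cycle needs $N+2$ packets: the first signal and $N+1$ helpers. We produce each of them by a \emph{chain} of amplifiers. The wave $I$ of each amplifier is the wave $P$ of the next, and the wave $P$ of the first is the pump. Waves that occur as $I$ in an amplifier are called \emph{seeded}.

At a gate, the \emph{two directions} of a wave are the lines spanned by the velocities of the other two waves relative to it.

\begin{lemma}\label{chain}
The constants $p_0,K_0,\delta$ and the chains can be chosen with the following properties.
\begin{enumerate}
\item[(i)] The chains have bounded length, and all begin with the same triad. In each chain, $0$ is uniformly interior to the convex hull of the velocities.
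\item[(ii)] Each seeded wavevector makes an angle at least $c$ with $e_1$.
\item[(iii)] The two directions of a wave at its first gate make angles at least $\theta^{-C}$ with its two directions at any later gate.
\item[(iv)] Lemma \ref{amp} applies at every amplifier, and the chains use disjoint pieces of the pump.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: wavevectors.} Fix a short interval of shapes close to $1/2$ but not containing it, and call these shapes \emph{free}. By \eqref{sym} and \eqref{der}, the two directions of $I$ in a free triad are neither parallel nor perpendicular to $k_I$. Choose $p_0$ large in terms of these angles.

If two consecutive triads both have shape $1/2$, exactly one coincidence of directions occurs for their common wave. It involves $c_S-c_I$ in the first triad. If the turns are opposite, this is parallel to $c_I-c_P$ in the second. By \eqref{der}, changing either one of the two shapes separates the directions at a nonzero rate. Hence (iii) holds when free shapes alternate with the shape $1/2$.

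A chain consists of the following triads, in this order.
\begin{itemize}
\item One fixed free triad, with a positive turn.
\item Two triads of shapes $1/2+\vartheta$ and $1/2$, with turns $+$ and $-$. The number $\vartheta$, with $\theta^{-C}\le\vartheta\le\Lambda^{-1}$, is chosen in Step 3.
\item Ten triads with positive turns, alternately free and of shape $1/2$.
\item $m$ blocks of four triads, alternately free and of shape $1/2$, with turns $+,+,-,-$.
\item One free triad. For a helper, it is followed by one more triad, described in Step 2.
\end{itemize}
Identify $\R^2$ with $\mathbb C$. By \eqref{der}, the factors by which a block can multiply the wavevector fill a neighborhood of a positive number. The logarithms of the factors for $m$ blocks then fill a disc of radius $cm$. The wavevectors to be reached lie in a fixed compact subset of $\R^2\setminus\{0\}$. So we reach them all if $m$ is large and $K_0$ is suitably chosen.

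Property (ii) is clear for the waves that have no adjustable shape before them, or none after them. Any other wave can be rotated slightly by changing a free shape on one side of it and compensating in a block on the other side. Compactness makes the angle uniform. The ten positive turns give (i). For $k_1,\dots,k_{N+1}$, property (iii) follows from \eqref{vel} and \eqref{sym}.

\emph{Step 2: the last amplifier.} Write $w'_S,w'_P$ for the velocities of $S,P$ relative to $I$. The cross-section of $I$ is parametrized by $a_1y_1w'_S+a_3y_3w'_P$.

The first signal has diameter $\sim R$ and action less than $\Lambda^{-2}$. It is therefore an $(R/\Lambda,\Lambda^2)$-target. Its directions at rung $0$ are within $O(p_0^{-1/2})$ of $k_0$ and $k_0^\perp$, which gives (iii).

For the helper of the expander, \eqref{sym}, \eqref{der} and \eqref{vel} provide a shape $1/2+O(\theta^{-1/2})$ for which $w_P'$ makes an angle $\sim\theta^{-3.7}$ with $c_N-u_N$. With $a_3=R\theta^{3.7}/\Lambda$, this helper is also an $(R/\Lambda,\Lambda^2)$-target, and (iii) holds.

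The helper of a rung has amplitude $\sim1$, thickness $1$ in $x_1$ and length $\sim\Lambda R$. For it we take $k_S$ close to the direction $-e_1$, with $\Lambda|k_S|\in\{1,4,9\}$. Then $w'_P$ makes an angle $\frac13|k_S|^{1/2}+O(|k_S|)$ with $q_j^\perp$, so one of the three choices satisfies (iii). The directions of the wave $P$ in this triad are within $O(\Lambda^{-1/2})$ of $k_P$ and $k_P^\perp$, so (iii) holds for it too. Furthermore,
\[
V\sim\Lambda^{-7/4},\qquad|w'_{P,1}|\sim\Lambda^{-1},\qquad\Lambda^{-1/2}\lesssim|w'_{S,1}|\lesssim1 .
\]
Take $a_1=(\Lambda|w'_{S,1}|)^{-1}$ and $a_3=(\Lambda|w'_{P,1}|)^{-1}$. Then $V(a_1a_3)^{1/2}\lesssim\Lambda^{-2}$, and the helper is an $(a_1,\Lambda^3R)$-target.

\emph{Step 3: moving back along the chain.} Given an $(a,L)$-target, use the mirror $P_0=\Lambda\chi(\xi)\chi(y_1/3L)$. The number $a_2<0$ is still free. On the cross-section of this mirror, the coordinates of the preceding amplifier satisfy
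\[
a_1'y_1'=m_{11}ay_1+m_{12}a_2y_2,\qquad a_3'y_3'=m_{21}ay_1+m_{22}a_2y_2 .
\]
The matrix $(m_{il})$ depends only on the two triads. Its entries are at most $\Lambda^C$. Its determinant $\Delta$ and the entries $m_{12},m_{22}$ have modulus at least $\Lambda^{-C}$, with one exception: $|m_{22}|\sim\vartheta$ between the second and third triads. Choose
\[
|a_2|=\frac{Fa}{|m_{22}|},\qquad a_1'\sim\frac{a|\Delta|}{\Lambda|m_{22}|},\qquad a_3'\sim a_1'\Big|\frac{m_{22}}{m_{12}}\Big| ,
\]
where $F$ is a large power of $\Lambda$, and $a_3'$ is adjusted to make the diagonal one of the lines $y_1'=\pm y_3'$.

Then $\Lambda\p_1'$ is comparable to $\p_1$, up to a small multiple of $\p_2$. The new amplitude is comparable to $(V'/V)|\Delta||Fm_{12}|^{-1/2}\le\Lambda^{-2}$. So the mirror is an $(a_1',\Lambda^CL)$-target. Between two nearly symmetric triads $a_1'\sim a/\Lambda$, except for the exceptional pair, where $a_1'\sim a/(\Lambda\vartheta)$. By Step 2, we can choose $\vartheta$ so that the first amplifier has $a_1=a_*$.

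Each chain thus needs a piece of the pump of length $\Lambda^CR$. For small $\delta$,
\[
(N+2)\Lambda^CR\le\theta^{2.15}.
\]
By Lemma \ref{expander}, the pump contains that many well separated pieces, and most of it remains unused.
\end{proof}

\subsection{General position}
Represent each wave by a straight line in space-time with velocity $c(k)$, and each gate by a vertex on three lines. The segment between consecutive vertices of a line is a \emph{flight}. All packets and gates have polynomial size. Choose powers $d_1\ll d_2\ll d\ll D$ of $\theta$, each sufficiently large compared with these sizes and with the preceding power.

In a cycle, the pump first flies for a time $C_1D$, where $C_1$ is a large constant. It then meets the first amplifiers of the chains at intervals $\sim cD/N$. The flights in the ladder last $\sim cD/(N\theta^{1/2})$. By Lemma \ref{chain}(i), each chain can join the pump to its vertex on the ladder by flights lasting $\sim D$. The admissible durations form a convex set that contains a ball of radius $\theta^{-C}D$ in its affine hull.

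For $n=0$ we place a pump of the form in Lemma \ref{expander} at the point $De_1$ at time $0$. The physical durations $\sim D_n\tau_n$ of the cycles decrease faster than geometrically. Their sum is the time $T$.

\begin{lemma}\label{generic}
The flights can be chosen so that the following holds for the lines of any three consecutive cycles.
\begin{enumerate}
\item[(G1)] Two lines without a common vertex are at distance at least $d$ at all times.
\item[(G2)] If the spatial projections of three lines pass within $d$ of a point at distance at most $\theta^3D$ from their vertices, then the three lines have a common vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the durations uniformly in the above balls, independently for each cycle. An affine function of the durations with gradient at least $\theta^{-C}$ has modulus less than $d'$ with probability at most $\theta^Cd'/D$.

Fix two or three lines. In each chain, delete three consecutive flights in the blocks, away from the vertices of these lines. Their space-time directions are uniformly independent, by Lemma \ref{chain}. What remains is a forest. Its edge lengths and the relative positions of its components are free coordinates, with polynomial distortion.

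For (G1), let the lines have velocities $c,c'$. It suffices to find a unit vector $e\perp c-c'$ such that the $e$-component of their difference has gradient at least $\theta^{-C}$. This is clear if they lie in different components. Otherwise join them by a shortest path, which runs along lines with velocities $c^1,\dots,c^l$. Varying the $i$th piece changes the component at the rate $e\cdot(c^i-c)$. If $c=c'$, use $i=1$. If $c\ne c'$, we need three of $c,c^1,\dots,c^l,c'$ to be polynomially far from collinear. By Lemma \ref{chain}(i) and (iii), any three consecutive ones are, unless the middle line is a pump and the outer velocities coincide. In that case $l\ge2$, and an adjacent triple works.

For (G2), suppose that the lines have no common vertex. We claim that one of them can be moved transversally in space, at a rate at least $\theta^{-C}$, while the others stay fixed. This is clear unless all lie in one component. In that case take a minimal subtree that meets all of them. It has a leaf at which exactly one of the lines meets the subtree in that leaf alone. Vary the edge at this leaf. The motion is transversal because the wavevectors of a triad are not parallel.

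If the other two projections make an angle at least $(d/D)^{1/2}$, the points within $d$ of both lie in a disc of radius $C(dD)^{1/2}$. The moving line meets this disc with probability at most $\theta^C(d/D)^{1/2}$. If the angle is smaller, those two lines have no common vertex. The claim also applies to that pair, and gives the same bound for the probability that they approach each other in the given region.

There are polynomially many conditions in each cycle. If $D/d$ is a large power of $\theta$, the total probability of failure is at most $\sum\theta_n^{-1}<1$.
\end{proof}

Cycles that are further apart are separated automatically. In physical units, the vertices of cycle $n$ lie within $CD_n\ell_n$ of a point of the positive $x_1$-axis at distance $\sim C_1D_n\ell_n$. We use seeded waves on all of $[0,T]$, and the other waves only from their first gate onward. By Lemma \ref{chain}(ii), for large $C_1$ the waves of cycle $n$ satisfy
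\begin{equation}\label{where}
c\big(D_n\ell_n+\kappa_n^{1/2}(T-t)\big)\le|x|\le C\big(D_{n+1}\ell_{n+1}+\kappa_n^{1/2}(T-t)\big).
\end{equation}
Here a pump is counted in the cycle that creates it.

The piece of the pump used by a chain is at a polynomial distance from the line of the pump. We compensate by changing three flights of that chain by polynomial amounts. Every packet then stays within a polynomial distance of its line. Section \ref{s3} now gives amplitudes $A^0$ that solve all the equations \eqref{twi} up to negligible errors. In $A^0$, every wave other than the first pump vanishes before its first gate.

\subsection{Tubes and the exact linearized problem}
Cut each seeded line at the middle time of its flight, and orient it away from the cut. Orient the other lines forward in time. At each cut, and at the start of the first pump, take a disc centered on the line that contains the packet. At each vertex take a centered coordinate box that contains the interaction in $A^0$. We leave room for the supports to grow as in (L).

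The \emph{tube} of a wave is the union of its oriented half-characteristics that start in its disc or in one of its boxes. We require that every characteristic of a tube that arrives at a gate pass through the box of that gate.

This is possible with boxes of polynomial size. At the first amplifiers use one common rectangle in $(y_1,y_2)$. The only other long sequence of gates is the ladder. There, with all $a_i=1$, the $y_2$-side is dictated by the helper alone, and the $y_1$-side does not affect the next box. The $y_3$-side is inherited with a polynomial addition and with the factor
\[
\frac{\det(c_{j+2}-c_{j+1},\,u_j-c_{j+1})}{\det(c_{j+2}-c_{j+1},\,u_{j+1}-c_{j+1})}=1-\big(\tfrac23+o(1)\big)p_j^{-1}<1,
\]
by \eqref{vel}.

By (G1) and \eqref{where}, two tubes meet only in the box of a common gate, and this box lies in all three of its tubes. The same is true after dilating all discs and boxes by a common factor in $[1,2]$.

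\begin{lemma}\label{solver}
For sources supported in the tubes, the linearization of \eqref{twi} at $A^0$ has a solution supported in the same tubes. It vanishes at the cuts, and the unseeded waves have zero incoming data. In each cycle, its space-time $L^2$ norm is at most $\theta^C\tau^{-1}$ times that of the sources in this and the adjacent cycles.
\end{lemma}

\begin{proof}
Apply Lemma \ref{goursat} at each gate, and integrate along the oriented characteristics between gates. The cuts decouple successive amplifiers of a chain from each other and from the ladder. Along the ladder, the product of the transfer norms is bounded, by Lemma \ref{ladder}(iv) and \eqref{sums}.

It remains to follow the pump through its $N+2$ amplifiers. Let $\Pi_i$ be the indicator of the set of $(y_1,y_2)$ for which $y_1$ or $y_2$ lies in the interval used by chain $i$. By the proof of Lemma \ref{goursat}, amplifier $i$ changes $\dot P$ by a function $\Delta_i=\Pi_i\Delta_i$ with $\|\Delta_i\|\le C\nu^2\|\Pi_i\dot P\|$, apart from the contribution of the sources. Since $\sum\Pi_i\le2$, the pointwise maximum $\dot P^*$ of $|\dot P|$ over these stages satisfies
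\[
\Big\|\sum_i|\Delta_i|\Big\|^2\le2\sum_i\|\Delta_i\|^2\le C\nu^4\|\dot P^*\|^2+\theta^C\|f\|^2 .
\]
The first term on the right is absorbed. The factor $\tau^{-1}$ bounds the length of the time interval in the units of the cycle.
\end{proof}

\section{Approximate solutions}\label{s5}

We return to physical variables and put $r=\langle x\rangle$. By \eqref{param} and \eqref{where}, on the tubes of a cycle,
\begin{equation}\label{orders}
|k|=r^{2+o(1)},\qquad\ell=r^{1+o(1)},\qquad\tau^{-1},\ \fr=r^{o(1)} .
\end{equation}
Here $o(1)\to0$ as $\kappa\to\infty$. In particular it is uniformly small when $\kappa_0$ is large.

\subsection{Profiles and power counting}
A \emph{harmonic} $\mu$ is $0$, a multiple of one wave, or an integer combination of the waves of one gate. Let $|\mu|$ be the least number of waves, taken with signs, that add up to $\mu$. Let $k_\mu\cdot x-\omega_\mu t$ be its phase. A \emph{profile} is a family $(U_\mu)$ that represents the real function
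\[
\sum_\mu U_\mu(t,x)e^{i(k_\mu\cdot x-\omega_\mu t)} .
\]
Multiples of a wave are supported in its tube, and mixed harmonics in the box of their gate. Products preserve this form.

Split a profile into three parts. The part $A$ consists of the packets \eqref{packet}, obtained by spectral projection. The part $B$ is the rest of the nonzero harmonics, and $U_0$ is the \emph{mean}. Split the residual $\cF(U)=\p_tU-\cN(U)$ into $f_A,f_B,f_0$ in the same way.

For $\mu\ne0$, measure the two components in units of $r^{-5}$ and $r^{-4}$. Then $A^0$ is $O(r^{o(1)})$. Measure both components of the mean in physical units. A correction or a residual has \emph{size $\beta$} if its parts are bounded by $\beta$ times the entries of this table:
\[
\begin{array}{c|ccc}
&A&B&\text{mean}\\\hline
\text{correction}&1&r^{-3/2}&r^{-11/2}\\
\text{residual}&1&r^{3/2}&r^{-11/2}
\end{array}
\]

Define the model operator $\cL$ as follows. On $A$ it is the linearization of \eqref{twi} at $A^0$. On the mean it is $\p_t-\cN_1$. On $B_\mu$ it is the matrix
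\[
-i\omega_\mu-\begin{pmatrix}0&|k_\mu|\\-|k_\mu|^2&0\end{pmatrix}.
\]
By Lemma \ref{nonres}, the inverse of this matrix on $B$ is $O(|\mu|^Cr^{-3+o(1)})$, in agreement with the table.

The next lemma counts $\p_x$, $r^{-2}\p_t$ and $|\mu|$ as quantities of order one. It loses a fixed number of them for each term $\cN_m$.

\begin{lemma}\label{count}
The residual $\cF(A^0)$ has size $r^{-1/2+o(1)}$. Suppose that $U-A^0$ has size $r^{-1/2+o(1)}$ and that $W$ has size $\beta\le r^{-1/2+o(1)}$. Then, term by term in the expansion of $\cN$,
\[
\cF(U+W)-\cF(U)-\cL W\quad\text{has size}\quad\beta r^{-1/2+o(1)} .
\]
\end{lemma}

\begin{proof}
We omit factors $r^{o(1)}$. The symbol of $G_0$ is smooth, and we expand it about $k_\mu$.

The linear terms have orders $r^3$, $r$ and $r^{-1}$, the last including gravity. The term of order $r$ acts from $A$ to $A$ as $c\cdot\nabla$. Its other parts give $f_B=O(\beta r)$ and $f_A=O(\beta r^{-1/2})$. Also $\p_tB=O(\beta r^{1/2})$.

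By Lemma \ref{analytic}(iii), $\cN_m$ has order $r^{-3(m-2)}$ in our units. The resonant part of $\cN_2(A,A)$ is \eqref{twi}. A mean of size $\beta$ is $O(\beta r^{-1/2})$ in these units. Every remaining nonlinear contribution to $f_A$ is therefore $O(\beta r^{-1/2})$, and every one to $f_B$ is $O(\beta)$.

For $f_0$, consider two opposite harmonics in \eqref{N2}. The first component is $O(\beta r^{-5}r^2r^{-4})$. In the second, the symbol is a multiple of $k'\cdot k''+G_0(k')G_0(k'')$, whose leading term vanishes at $k''=-k'$. That component is thus $O(\beta r^2r^{-8})$. Cubic and higher terms are $O(\beta r^{-7})$, and products of two means are smaller. Hence $f_0=O(\beta r^{-6})$.

The same count with $\beta=1$ treats $\cF(A^0)$.
\end{proof}

\subsection{A formal solution without seeds}

\begin{proposition}\label{formal}
There is a profile $U^1$ with $|\mu|\lesssim1$ such that $U^1-A^0$ has size $r^{-1/2+o(1)}$ and the residual has size $r^{-M/5}$. A derivative $\p_x$ costs $r^{-1+o(1)}$, and $\p_t$ costs $r^{o(1)}$. Every wave other than the first pump vanishes, with its harmonics, before its first gate.
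\end{proposition}

\begin{proof}
Keep the terms $\cN_m$ with $m\le M$, and expand their symbols to order $M$. The omitted terms are $O(r^{C-M/4})$, because the local $X$ norm of the profiles is at most $r^{-1/4}$. The truncated operator is differential. So it preserves slowness, and it produces admissible sources from admissible profiles.

We make $M$ corrections, each solving $\cL W=-\cF(U)$ approximately. The $m$th is switched on, by a cutoff in $r$, where $M\ge m$. The part $B$ is found algebraically. For the mean we integrate $\p_t\eta_0=f$ and $\p_t\psi_0+g\eta_0=f'$ in time, since the other terms of $\cN_1$ gain $r^{-2+o(1)}$. For $A$ we use (L), first in the ladder, then in the expander, then in the amplifiers.

Each step couples only neighboring cycles, so the cost of derivatives stays below $\fr=\theta^{CM}$ in the units of a cycle. By Lemma \ref{count}, each step gains $r^{-1/2+o(1)}$. It remains to arrange the slowness required by (L).

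Call amplifiers and expanders \emph{sensitive}, and likewise the flight by which the wave $P$ arrives at such a gate $e$. Let $Z_e$ be the vector field of $e$. The difficulty is that a packet leaves a mean behind it, which a sensitive flight may cross later. We avoid this by solving $\p_tu=f$ in the form
\begin{equation}\label{split}
u=\int_0^t\varpi f\,dt'-\int_t^T(1-\varpi)f\,dt' ,
\end{equation}
with a function $\varpi(t,x)$ chosen as follows.

Cover the plane by discs of radius $d_2$, in the local units. Suppose that sensitive flights pass over the threefold enlargement of a disc. By (G2) they lie on at most two lines. On this disc let $\varpi$ rise from $0$ to $1$ during a time $d_2$, centered at the average of their passage times. On the other discs let $\varpi=1$. Glue with a partition of unity. Since $d_2$ is large, $\varpi$ is slow along all the vectors used below.

At distance more than $d_1/2$ from a vertex, the projections of its three tubes are disjoint. Over each point, take the smallest time interval that contains the tubes under consideration and the set $\{0<\varpi<1\}$. The \emph{zone of a sensitive gate} is the union of these intervals over the disc of radius $d_1$ about it. The \emph{zone of a sensitive flight} is their union over the projection of its tube, outside the discs of radius $d_1/2$ about its ends. By (G1) and (G2), no other tube enters a zone. By \eqref{split}, the mean in a zone depends only on the sources in that zone.

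We maintain two properties. In the zone of $e$, all quantities are slow along $Z_e$. In the zone of the flight into $e$, they are slow along both $Z_e$ and $d_1(\p_t+c_P\cdot\nabla)$. Where zones overlap, all these conditions hold jointly. They are true for $A^0$, and they are preserved by the differential operator, by the solution for $B$ and by \eqref{split}. They are preserved along a flight and at its final gate by transport and by (L). At an expander, $Z_e$ is a multiple of the transport field of the signal, so slowness of the signal follows from its equation.

Consider finally the start of a flight. For a seeded wave, split the source by a smooth cutoff in the annulus between $d_1/2$ and $d_1$. Solve the earlier part backward, into its amplifier, and the later part forward. In the annulus the result depends only on sources there, so both zones keep their properties. For a pump, $Z_e$ is a bounded combination of the vector field of the preceding gate and of $d_1(\p_t+c_P\cdot\nabla)$. Slowness along the latter follows from the transport equation. Each piece of the pump is changed by only one amplifier, so the losses at its gates do not multiply.

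This completes the induction. The last assertion follows from Lemma \ref{amp}.
\end{proof}

\subsection{Exponential accuracy}
Let $t_n$ be the starting time of cycle $n$. For $Q\ge1$ define
\[
|Y|_\rho=\sum_\alpha\frac{(\rho Q^{-3})^{|\alpha|}}{|\alpha|!^2}\|\p_x^\alpha Y\|_X .
\]

\begin{proposition}\label{approx}
There are an absolute constant $c>0$ and a smooth function $U^a$ on $[0,T]\times\R^2$ with the following properties.
\begin{enumerate}
\item[(a)] $|\p_tU^a-\cN(U^a)|\le Ce^{-r^c}$.
\item[(b)] $|\chi(x/Q)U^a(t)|_2\le\eps_0/4$ for all large $Q$ and all $t$.
\item[(c)] For $\sigma<2$, $U^a$ is bounded in $\cC^\sigma\cap\cH^{\sigma-1/2}$, with norm tending to $0$ as $\kappa_0\to\infty$.
\item[(d)] On $[0,t_{n+1}]$, for all $s$ and all $0<\eps<1/4$,
\[
\|(U^a,\p_tU^a)\|_{\cH^s}\le C_s\kappa_n^{2s+C},\qquad\int_0^{t_{n+1}}\|U^a\|_{\cC^{2+\eps}}dt\le\theta_n^C\kappa_n^{2\eps}.
\]
\item[(e)] $\|\eta^a\|_{H^2}$, $\|\p_t\eta^a\|_{H^{1/2}}$ and $\|\nabla\p_t\eta^a\|_{L^\infty}$ tend to infinity as $t\nearrow T$.
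\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the operator and the norms.} Let $(\chi_i)$ be a partition of unity subordinate to discs of radius $r^{1/2}$, which we call cells. Let $\tilde\chi_i$ be a cutoff equal to $1$ on the doubled cell. Replace $\cN(U)$ by $\sum\chi_i\cN(\tilde\chi_iU)$. By Lemma \ref{analytic}(ii), this changes it by $O(e^{-cr^{1/2}})$. The new operator acts on profiles through its multilinear expansion, and it enlarges supports by $O(r^{1/2})$.

For a correction or a residual, normalized by the table, put
\[
\|f\|_{\rho,m}=\sum_\mu e^{\rho|\mu|}\sum_{l,\alpha}\frac{\rho^{2l+|\alpha|}}{(2l+|\alpha|)!^2}\big\|r^{m-2l}\p_t^l\p_x^\alpha f_\mu\big\|_{L^2([0,T]\times\R^2)},\qquad1\le\rho\le2 .
\]
These sums obey the product rule, with the corresponding $L^\infty$ sums for the other factors. A fixed number of operations $\p_x$, $r^{-2}\p_t$, $|\mu|$ costs $(\rho-\rho')^{-C}$ when $\rho$ is lowered to $\rho'$. The variation of $r^{-2l}$ over a cell is absorbed as well, provided that $\rho-\rho'\ge r^{-1/3}$.

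Lemma \ref{count} holds in these norms with such a loss, and with an absolute exponent $C$. Indeed, translation invariance gives the Leibniz rule for each term of the expansion. On a cell, the $X$ norms of our profiles, summed with the above weights, are at most $r^{-1/4}$. By Lemma \ref{analytic}(i), the term of degree $l$ therefore contributes at most $r^C(Cr^{-1/4})^{l-1}$ times the correction. The term-by-term count is needed only for boundedly many degrees.

\emph{Step 2: smoothing.} Extend $U^1$ slightly in $t$. On each cell, convolve it with a compactly supported Gevrey kernel, at scale $1$ in $x$ and $r^{-2}$ in $t$, whose moments of orders $1,\dots,M$ vanish. Do the same with $A^0$. The changes are $O(r^{-M/2})$, so Lemma \ref{solver} still holds.

A derivative of order $l$ now obeys a Gevrey bound with the additional factor $r^{-\min(l,M)/2}$. Derivatives of the residual of order at most $M$ are small by Proposition \ref{formal}, and the others are small by this factor. Since $M\to\infty$, the residual $f_1$ has $\|f_1\|_{2,m}<\infty$ for every $m$. Moreover $\|f_1\|_{2,100}$ is small when $\kappa_0$ is large.

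\emph{Step 3: inverting $\cL$.} For $A$ we now use Lemma \ref{solver}, which needs no slowness. Spatial derivatives preserve its boundary conditions. Commutators contain a derivative of $A^0$, which gains $r^{-1/2}$, so they are absorbed. For $B$ we invert the matrix. For the mean we use
\[
\sum_i\tilde\chi_i\int_0^te^{(t-t')\cN_1}\chi_if\,dt' .
\]
The symbol of $e^{t\cN_1}$ is smooth, and its derivatives grow polynomially. So the error caused by the cutoffs gains $r^{-1}$, with a fixed loss of derivatives.

Time derivatives of $A$ and of the mean are recovered from their equations. These express $r^{-2}\p_t$ through at most two spatial derivatives, with coefficients $O(r^{-1+o(1)})$.

Combining this with Lemma \ref{count}, we obtain the following. Suppose that $f$ is supported in $r\ge r_*$, and that $\rho-\rho'\ge r_*^{-1/7}$. Then there is a correction $W$ with
\begin{equation}\label{step}
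\begin{gathered}
\|W\|_{\rho',m-1}\le C_m(\rho-\rho')^{-C}\|f\|_{\rho,m},\\
\|\cF(U+W)-\cF(U)+f\|_{\rho',m}\le C_m(\rho-\rho')^{-C}r_*^{-1/4}\|f\|_{\rho,m}.
\end{gathered}
\end{equation}
It is supported in $r\ge r_*^{1-o(1)}$. This holds while $U-U^1$ and $W$ are small in the norm with $m=99$.

\emph{Step 4: iteration.} Let $\rho_j=1+1/j$ and $r_j=j^{C_2}$, with $C_2$ a large absolute constant. At step $j$ set aside $\chi(x/r_j)f_j$. Apply \eqref{step} to the rest of $f_j$, and call the new error $f_{j+1}$.

All supports are far from the origin when $\kappa_0$ is large. So for $m=100$ the norm of $f_j$ is at least halved at every step. For any other $m$ it is halved from some step on. The supports stay in the dilated tubes, because step $j$ increases the dilation factor by at most $r^{-1/3}\le j^{-2}/10$.

The corrections converge in $\|\cdot\|_{1,m}$ for every $m$. Let $U^a$ be the function represented by the limit. Its residual is the sum of the terms set aside. At radius $r$, only the steps with $2r_j\ge|x|$ contribute. This proves (a).

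\emph{Step 5: the bounds.} The difference $U^a-U^1$ contains the seeds. It decays rapidly with all its derivatives, uniformly on $[0,T]$. The mean of $U^1$ is $O(r^{-5})$ with all spatial derivatives. The oscillating part of $U^1$ in cycle $n$ is present only for $T-t\lesssim D_n\tau_n$. For bounded $\sigma$, its norms in $\cC^\sigma$ and $\cH^{\sigma-1/2}$ are at most $\theta_n^C\tau_n^{-1}\kappa_n^{\sigma-2}$, and its wavenumbers are $O(\theta_n\kappa_n)$. These facts and \eqref{orders} give (b), (c) and (d).

During cycle $n$, the pump used in cycle $n-1$ has passed all its gates and meets no other tube. Its unused part has action at least $\theta_{n-1}^2$ and amplitude at least $\theta_{n-1}^{-C}$, in the units of that cycle. The corrections are smaller by $r^{-1/3}$. So the first two norms in (e) are at least $c\theta_{n-1}$, and the third is at least $\theta_{n-1}^{-C}\tau_{n-1}^{-1}$.
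\end{proof}

The error in (a) does not tend to zero as $t\nearrow T$. We correct this near the origin.

\begin{lemma}\label{core}
There are absolute constants $C_3,c>0$ with the following property. For large $Q$ there is a function $U^Q$ on $[T-Q^{-C_3},T]$ such that
\begin{gather*}
\|\p_tU^Q-\cN(U^Q)\|_{L^2}+\|U^{2Q}-U^Q\|_{L^2}\le e^{-Q^c},\\
\|U^Q-U^a\|_{\cH^5}\le Q^{-1},\qquad\|(1,\p_t)(U^Q-U^a)\|_{\cH^s}\le C_sQ^{3s+C},
\end{gather*}
wherever these expressions are defined.
\end{lemma}

\begin{proof}
Start from $Y_0=\chi(x/Q)U^a(T)$, and put $Y_{j+1}=Y_0-\int_t^T\cN(Y_j)dt'$. Lower the radius in $|\cdot|_\rho$ by $1/(2Q)$ at each step. By Lemma \ref{analytic}(i) and Proposition \ref{approx}(b), successive differences are multiplied by at most $CQ^{15}(T-t)$. After $Q$ steps we obtain a function $Y^Q$ with $|Y^Q|_1\le\eps_0/2$ and with residual at most $2^{-Q}$.

Let $|w|_1\le1$. Approximate $w$ on discs of radius $Q^{-5}$ by Taylor polynomials of degree $Q$. Markov's inequality gives
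\[
\|w\|_{X(B(x,1))}\le Q^C\sup_{B(x,2)}|w|+2^{-Q}.
\]
Apply this to $w=Y^Q-\chi(x/Q)U^a$, which vanishes at $t=T$. Fix $x_0$ with $Q/8\le|x_0|\le3Q/4$, and put $m(t)=\sup_xe^{-c_0|x-x_0|}|w|$. Lemma \ref{analytic}(ii) and Proposition \ref{approx}(a) give
\[
m(t)\le\int_t^T\big(Q^Cm+e^{-Q^c}\big)dt' .
\]
For large $C_3$, it follows that $|w(t,x_0)|\le e^{-Q^c}$. The same argument compares $Y^Q$ and $Y^{2Q}$ on $|x|\le3Q/4$.

Set $U^Q=U^a+\chi(4x/Q)(Y^Q-U^a)$. The first estimate follows from these comparisons and Lemma \ref{analytic}(ii), after decreasing $c$. The others follow from the Gevrey bounds and from $U^Q(T)=U^a(T)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

Let $Q_0=T^{-1/C_3}$, which is large when $\kappa_0$ is. Let $Q$ range over the numbers $2^iQ_0$, and put $T_Q=T-Q^{-C_3}$. Suppose that $T_{2Q}$ lies in cycle $n$. Since $T-t_n\sim D_n\tau_n$, formula \eqref{param} gives
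\[
\theta_n=Q^{o(1)} .
\]

We use Lemma \ref{stab} with H\"older exponent $M^{-20}$, where $M=M(\kappa_n)$. For $s\le M$, its constants are at most $\log\theta_n$, by the choice of $M$. By Proposition \ref{approx}(d), we may take $K=\theta_n^C=Q^{o(1)}$. By interpolation, the errors in Lemma \ref{core} are at most $e^{-Q^c/2}$ in $\cH^5$ up to time $T_{2Q}$. They are therefore much smaller than Lemma \ref{stab} requires.

Let $U_Q$ be the exact solution with $U_Q(T_Q)=U^Q(T_Q)$. We claim that it exists on $[0,T_Q]$ and satisfies there
\begin{equation}\label{ind}
\|U_Q-U^a\|_{\cH^5}\le2Q_0^{-1},\qquad\|U_Q\|_{\cH^s}\le C_se^{Q^{o(1)}},\qquad\|U_{2Q}-U_Q\|_{\cH^5}\le e^{-Q^c/10}.
\end{equation}
The first interval is the single point $T_{Q_0}=0$. To pass from $Q$ to $2Q$, apply Lemma \ref{stab} twice. On $[T_Q,T_{2Q}]$ take $Y=U^Q$. This shows that $U_{2Q}$ reaches time $T_Q$, where it is within $2e^{-Q^c/4}$ of $U^Q(T_Q)=U_Q(T_Q)$. On $[0,T_Q]$ take $Y=U_Q$. Its H\"older norms are controlled by the first bound in \eqref{ind} and by Proposition \ref{approx}. This gives the third bound. The first follows by summing the increments. The second follows from \eqref{PN} on the whole interval. This proves the claim.

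By \eqref{ind} and interpolation, $U_Q$ converges in $C([0,t];\cH^s)$ for every $t<T$ and every $s$. The limit $U\in C([0,T);\cH^\infty)$ solves \eqref{ww}, and
\begin{equation}\label{close}
\sup_{t<T}\|U-U^a\|_{\cH^5}\le2Q_0^{-1}.
\end{equation}
Proposition \ref{approx}(c) now gives part (1), and $T<\eps$, when $\kappa_0$ is large.

On $[T_Q,T_{2Q}]$, the difference $U-U^Q$ is at most $e^{-Q^c/20}$ in $\cH^5$. By the equations, $\p_t(U-U^Q)$ is bounded there in $\cH^3$. Moreover $U^Q=U^a$ for $|x|\ge Q$. This region contains the pump used to prove Proposition \ref{approx}(e), because $Q=\kappa_n^{o(1)}$. Hence $\|\eta\|_{H^2}$, $\|\p_t\eta\|_{H^{1/2}}$ and $\|\nabla\p_t\eta\|_{L^\infty}$ tend to infinity.

Finally, $\p_t\eta=v_3-(v_1,v_2)\cdot\nabla\eta$ on the surface, while $v$ and $\nabla^2\eta$ are bounded. So $\|\nabla v\|_{L^\infty}\to\infty$, which completes part (2). \qed

\section{Proof of Theorem \ref{sharp}}\label{s7}

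For $\sigma>2$, the assertion follows from \eqref{PN} and the local theory; this is the result of \cite{PN}. For $\sigma<2$, the solution of Theorem \ref{main} is a counterexample.

For that solution $\eta$ is small in $C^{5/2-\eps}$, and by Schauder estimates $v$ is small in $C^{1-\eps}$. Since $H=-\Delta\eta+O(|\nabla\eta|^2|\nabla^2\eta|)$ and $\eta$ is bounded in $L^2$, we have $\|H\|_{L^2}\to\infty$. Multiplication by the Lipschitz function $\sqrt{1+|\nabla\eta|^2}$ is uniformly bounded on $H^{1/2}$. Therefore $\|v_n\|_{H^{1/2}}\ge c\|\p_t\eta\|_{H^{1/2}}\to\infty$. \qed

\end{document}
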